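\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Lyapunov stable isolated equilibria of smooth potentials without a local minimum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $k\geq 1$ we construct a $C^\infty$ potential on the plane, topologically equivalent to $\re z^k$, whose only critical point is Lyapunov stable for every smooth kinetic energy. Thus the converse of the Lagrange--Dirichlet theorem fails for isolated equilibria of smooth potentials. With two degrees of freedom, the maximum is the only topological type of isolated critical point that forces instability. We also obtain stable equilibria of any index with four or more degrees of freedom, and an analytic potential without critical points in which every motion is bounded.
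\end{abstract}

\medskip

\centerline{{\bf 1. Introduction.}}

\medskip

One of the oldest problems of stability theory is to decide, from the potential energy alone, whether an equilibrium of a conservative mechanical system is stable.

By the Lagrange--Dirichlet theorem, a strict local minimum of the potential is a stable equilibrium. The study of the converse goes back to Lyapunov (\cite{Ly}). Hagedorn (\cite{Ha}) proved that a strict local maximum is unstable. For analytic potentials, the instability of an isolated critical point that is not a minimum is Problem 1971-4 of \cite{A}. It was established for two degrees of freedom by Palamodov and by Taliaferro (\cite{P1}, \cite{T}), and Palamodov treated the general analytic case in \cite{P2}.

For $C^\infty$ potentials the unrestricted converse is false, as Painlev\'e observed (\cite{Pai}). In Wintner's example $e^{-1/x^2}\cos(1/x)$ (\cite{Wi}) the particle is held by hills which accumulate at the origin. Laloy (\cite{L}) showed that the origin is also stable for
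\[
e^{-1/x^2}\cos(1/x)-e^{-1/y^2}\bigl(\cos(1/y)+y^2\bigr),
\]
although this function is negative on the punctured diagonal. Here each variable is held by its own hills. In these examples the equilibrium is a limit of other equilibria, and these are what make it stable. The hypothesis of isolation excludes this mechanism, and leaves the following question.

\medskip

{\em Let $0$ be an isolated critical point of a $C^\infty$ potential, and suppose that it is not a local minimum. Must the equilibrium be unstable?}

\medskip

The answer is affirmative with one degree of freedom. It is affirmative in every dimension if friction is added (see \cite{RHL} and the Final Remarks). We know of no earlier answer for conservative systems with two or more degrees of freedom. Among related results, Bertotti and Bolotin (\cite{BB}) found a smooth planar potential which is stable for one kinetic energy and unstable for another, and Ure\~na (\cite{U}) found one whose isolated maximum is a limit of periodic orbits.

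For general dynamical systems it is known that stability says little about the topology of an isolated rest point. In dimension at least three, a stable zero of a vector field can have any index (Erle, \cite{E}; Bonatti and Villadelprat, \cite{BV}). Ruiz del Portal and Salazar (\cite{RS}) proved that the indices of the iterates of a homeomorphism of $\R^3$ at a stable fixed point can outgrow any given sequence. They begin with an unstable model, assembled from cones, which determines the indices. Then they obstruct each way of escape with a sequence of Wilson plugs (\cite{W}) converging to the fixed point. The plugs add no fixed points and leave the indices unchanged.

In this paper we carry that scheme over to mechanics, and answer the question in the negative.

\begin{Thm}
For every integer $k\geq1$ there is a $C^\infty$ function $V:\R^2\to\R$ with the following properties.

a) $V=\re(\Psi^k)$, where $\Psi$ is a homeomorphism of $\R^2=\C$ which fixes $0$ and restricts to a real-analytic diffeomorphism of $\R^2\setminus\{0\}$. The origin is the only critical point of $V$, it is not a local minimum, and $i(\nabla V,0)=1-k$.

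b) For every $C^\infty$ Riemannian metric $g$ defined near $0$, the origin is a Lyapunov stable equilibrium of the system with kinetic energy $\frac12 g(\dot q,\dot q)$ and potential $V$.
\end{Thm}

An isolated critical point of a smooth function of two variables is either a strict extremum or topologically equivalent to $\re z^k$ for some $k\geq1$ (\cite{Pr}). So Theorem 1, together with the theorems of Lagrange--Dirichlet and Hagedorn, settles the topological form of the problem in the plane: {\em every type of isolated critical point, except the maximum, occurs at a stable equilibrium.}

\begin{Thm}
Let $n\geq2$ and $d\in\Z$, with $d\leq0$ if $n\leq3$. There is a $C^\infty$ function $V:\R^n\to\R$ such that $0$ is its only critical point, $0$ is not a local minimum, $i(\nabla V,0)=d$, and $0$ is Lyapunov stable for $\ddot q=-\nabla V(q)$.
\end{Thm}

If the plugs are sent to infinity, we get a Newtonian counterpart of the bounded flows without rest points of Jones and Yorke (\cite{JY}).

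\begin{Thm}
There are a real-analytic function $V:\R^2\to\R$ and constants $0<c_1<c_2$ such that $c_1\leq|\nabla V|\leq c_2$ everywhere and every solution of $\ddot q=-\nabla V(q)$ is bounded on $\R$.
\end{Thm}

Wilson's plug cannot be used here, because we are only allowed to change the potential. Its replacement is the main new ingredient. The particle is made to enter a narrowing valley from the side, with almost no speed. It then swings across the valley, and the centrifugal force keeps it from descending, much as in a magnetic mirror. The potential has no critical point in the region involved. To make the plug independent of the kinetic energy we use the familiar fact that invariant tori separate a three-dimensional energy level.

\medskip

We write $i(X,0)$ for the Poincar\'e--Hopf index of a vector field $X$ at $0$, and $g_0$ for the Euclidean metric. Background on the stability problem can be found in \cite{AKN} and \cite{RHL}, and on the differential topology we use in \cite{Hi}.

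\bigskip

\centerline{{\bf 2. Preliminary definitions and some basic examples.}}

\medskip

Let $g$ be a Riemannian metric and $V$ a function, both $C^\infty$. A {\em motion} of $(g,V)$ is a solution of the Euler--Lagrange equations of $\frac12g(\dot q,\dot q)-V(q)$. Its {\em energy} $E=\frac12g(\dot q,\dot q)+V(q)$ is constant, so $V(q(t))\leq E$ for all $t$. If $q(t)$ is a motion, so is $q(-t)$.

A critical point $0$ of $V$ is {\em Lyapunov stable} if every neighborhood of $(0,0)$ in phase space contains, for all $t\in\R$, the motions that start close enough to $(0,0)$. A motion {\em crosses} an annulus if it has an arc in the closed annulus joining the two boundary circles.

\begin{Remark}
Let $\mu,\lambda>0$. Up to a linear change of time, the motions of $(\mu^2g,\lambda V)$ with energy $\lambda E$ are the motions of $(g,V)$ with energy $E$.
\end{Remark}

We shall use three classical results.

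\medskip

\noindent{\bf Twist theorem} (Moser, \cite{M}; see also \cite{He}). {\em There is an integer $r_0$ with the following property. Let $\Pi_0(\vartheta,c)=(\vartheta+\theta(c),c)$ be a $C^\infty$ map of $(\R/2\pi\Z)\times[c',c'']$, with $\theta'$ nowhere zero. Let $\Pi$ be a $C^\infty$ embedding of this annulus in the cylinder such that every essential simple closed curve meets its image. If $\Pi$ is close enough to $\Pi_0$ in the $C^{r_0}$ norm, it leaves invariant the graph of a continuous function $\R/2\pi\Z\to(c',c'')$.}

\medskip

\noindent{\bf Disc theorem} (see \cite{Hi}, Chapter 8). {\em Let $e$ and $e'$ be orientation preserving smooth embeddings of a finite disjoint union of closed discs in a connected oriented surface without boundary. Then $\Phi\circ e=e'$ for some compactly supported diffeomorphism $\Phi$ of the surface.}

\medskip

\noindent{\bf Approximation theorem} (Whitney, \cite{Wh}; see also \cite{Hi}, Chapter 2). {\em Let $F$ be a $C^\infty$ diffeomorphism of an open set $\Omega\subset\R^2$. Let $\{C_j\}$ be a locally finite family of compact subsets of $\Omega$, and let $r_j\in\mathbb N$ and $\delta_j>0$. There is a real-analytic diffeomorphism $F'$ of $\Omega$ such that $\|F'-F\|_{C^{r_j}(C_j)}<\delta_j$ for all $j$.}

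\medskip

The last statement combines Whitney's theorem with the openness of the set of diffeomorphisms in the strong topology.

\medskip

\noindent{\bf 2.1 Examples.}

\medskip

{\bf 1.} Let $P(z)=\re z^k$. Its gradient is $k\bar z^{k-1}$, which has no zeros in $\C\setminus\{0\}$ and has degree $1-k$ on the circles centered at $0$. The set $\{P<0\}$ consists of $k$ sectors. A particle released at rest on the bisector of one of them moves away along it. These sectors are the ways of escape that we must close.

\medskip

{\bf 2.} In the plane of the variable $w=u+iv$, put
\[
G(v)=\tfrac12(v^2+v^4),\qquad W(w)=\tfrac12u^2+G(v)-1,\qquad B(w)=e^{-2u}W(w).
\]
For $|v|<\pi$ we regard $(u,v)$ as logarithmic polar coordinates of the point $\xi=e^w$, and we write $B_*(\xi)=B(w)$. In these coordinates $g_0=e^{2u}(du^2+dv^2)$. The Hamiltonian of $(g_0,B_*)$ is therefore $e^{-2u}K$, where
\begin{equation}\label{K}
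K=I+h-1,\qquad I=\tfrac12(p_u^2+u^2),\qquad h=\tfrac12p_v^2+G(v).
\end{equation}
The function $h$ is a first integral. At energy zero, $I+h=1$.

The set $D=\{W\leq0\}$ is compact and convex, and it lies in $\{|u|\leq\sqrt2,\ |v|\leq1\}$. The derivative $\partial_vB$ vanishes only for $v=0$, and
\[
\partial_uB(u,0)=e^{-2u}(2-u)(1+u).
\]
Hence $w_0=(-1,0)$ is the only critical point of $B$ in $D$. Since $B$ is negative inside $D$ and zero on $\partial D$, it is the unique minimum point of $B|_D$.

Consider a motion of energy zero which starts near the point $w_1=(0,1)\in\partial D$. It has $h$ close to $1$, so $I$ is close to $0$ and $u$ stays small. It never comes near $w_0$. We may thus discard a neighborhood of the minimum without affecting these motions.

\medskip

{\bf 3.} We now check that the useful part of $B$ is a linear function in suitable coordinates, and we fix the notation for the plug.

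Let $w\in D\setminus\{w_0\}$ and $b=B(w)$, so that $B(w_0)<b\leq0$. The function $W-be^{2u}=e^{2u}(B-b)$ is convex, negative at $w_0$ and zero at $w$. Its derivative at $w$ in the direction $w-w_0$ is therefore positive, and so is that of $B$.

By compactness of $\partial D$, the same holds slightly beyond $D$. So there are $\delta_0>0$ and a bounded open set $D'\supset D$, star-shaped about $w_0$ and contained in $\{|v|<2\}$, with this property: along each ray of $D'$ issuing from $w_0$, the function $B$ increases from $B(w_0)$ to $\delta_0$, with positive derivative away from $w_0$.

Let $\Sigma=\{v=0,\ u\leq-1\}$, and for $w\notin\Sigma$ let $\tau(w)\in(-\pi,\pi)$ be the argument of $w-w_0$. Then
\[
\chi=B+i(\tau-\pi/4)
\]
is an orientation preserving diffeomorphism from $D'\setminus\Sigma$ onto the open rectangle
\[
R=(B(w_0),\delta_0)\times(-5\pi/4,3\pi/4)\subset\C .
\]
We have $\re\chi=B$ and $\chi(w_1)=0$. We denote the points of $R$ by $\zeta$.

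Choose $\rho>0$ so small that $\{|\zeta|\leq2\rho\}\subset R$ and $G(v)>9/10$ on $\chi^{-1}(\{|\zeta|\leq\rho\})$. The set
\[
C=\{w\in D':\ B(w)\leq\rho/2,\ u\geq-3/4\}
\]
is compact and misses $\Sigma$. Choose a rectangle
\[
R_1=[x_0,\rho/2]\times[y_0,y_1]\subset R,\qquad x_0<-\rho,\quad y_0<-\rho,\quad y_1>\rho,
\]
which contains $\chi(C)$ and whose left, upper and lower sides miss $\chi(C)$. Let $N^{out}$ be the union of these three sides, and put
\[
N=R_1\cap\{|\zeta|\geq\rho\},\qquad N^{in}=N\cap\{|\zeta|=\rho\},\qquad Q=\chi^{-1}(N).
\]
By construction,
\begin{equation}\label{ends}
G(v)>9/10\ \text{ on }\chi^{-1}(N^{in}),\qquad u<-3/4\ \text{ on }\chi^{-1}(N^{out}).
\end{equation}

Fix $\eta\in(0,1/32)$ so small that $\{W\leq\eta\}\subset\{w\in D':B(w)<\rho/2\}$. Then
\begin{equation}\label{inside}
\{W\leq\eta,\ u\geq-3/4,\ G(v)\leq7/8\}\subset int(Q).
\end{equation}
Indeed, $\chi$ sends a point of this set into $R_1$, away from its four sides and outside the disc $\{|\zeta|\leq\rho\}$.

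Finally, let
\[
O=\{\zeta\in R:\ |\zeta|>3\rho/4,\ \re\zeta<2\rho/3\}.
\]
This is an open rectangle with a notch in its right side. It is simply connected, it contains $N$, and it misses the half-line $[0,\infty)$. Choose a smooth closed disc $\Delta\subset O$ with $N\subset int(\Delta)$. The map
\[
\sigma=\exp\circ\chi^{-1}:\Delta\to\R^2
\]
is an orientation preserving embedding, because $|v|<\pi$ on $D'$. It satisfies
\begin{equation}\label{linear}
B_*(\sigma(\zeta))=\re\zeta .
\end{equation}

\bigskip

\centerline{{\bf 3. The construction of the potentials. Proof of the Theorems.}}

\medskip

We first show that the obstacle found in Example 2 survives perturbation. Put $r=r_0+1$.

\begin{Lemma}
There is $\eps\in(0,\rho/4)$ with the following property. Let $g$ be a $C^\infty$ metric and $U$ a $C^\infty$ function on $\sigma(\Delta)$ such that
\[
\|g-g_0\|_{C^r}<\eps,\qquad\|U-B_*\|_{C^r}<\eps .
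\]
Then no motion of $(g,U)$ with energy $|E|<\eps$ has an arc in $\sigma(N)$ joining $\sigma(N^{in})$ to $\sigma(N^{out})$.
\end{Lemma}

\noindent{\bf Proof.} Let $H$ be the Hamiltonian of $(g,U)$ in the coordinates $(u,v,p_u,p_v)$, and let $\widetilde K=e^{2u}(H-E)$. Up to a change of time, the motions of energy $E$ are the orbits of the Hamiltonian $\widetilde K$ in the level $\{\widetilde K=0\}$.

The function $\widetilde K$ is a positive definite quadratic form in $p$, close to $\frac12|p|^2$, plus a function close to $W\geq-1$. So, for small $\eps$, the part of $\{\widetilde K=0\}$ over $Q$ lies in $Q\times\{|p|\leq2\}$. On this compact set $\widetilde K$ tends to the function $K$ of (\ref{K}) in the $C^r$ norm as $\eps\to0$, uniformly in $g$, $U$ and $E$. In particular we may assume that $|K|<\eta$ on the part of $\{\widetilde K=0\}$ over $Q$.

Suppose that an arc as in the statement exists. By (\ref{ends}), we have $h\geq G(v)>9/10$ at one of its ends. At the other end $I>9/32$, and hence
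\[
h<1+\eta-9/32<3/4 .
\]
So the arc has a subarc which joins $\{h=7/8\}$ to $\{h=3/4\}$ inside the set
\[
S=\{3/4\leq h\leq7/8,\ |K|\leq\eta\}.
\]
We shall see that this is impossible.

On $S$ we have $0<1/8-\eta\leq I\leq1/4+\eta<9/32$. It follows that $|u|<3/4$ on $S$. Also $W\leq K\leq\eta$, $G(v)\leq7/8$ and $|p|<2$ there. By (\ref{inside}), $S$ is a compact subset of $int(Q)\times\{|p|<2\}$, where $\widetilde K$ is close to $K$.

Since $I>0$ on $S$, we can use the symplectic coordinates $(\varphi,I)$ given by $u=\sqrt{2I}\sin\varphi$, $p_u=\sqrt{2I}\cos\varphi$. Let $Y$ be the annulus $\{3/4\leq h\leq7/8\}$ in the $(v,p_v)$-plane. As $\partial K/\partial I=1$, for small $\eps$ the set $S\cap\{\widetilde K=0\}$ is a graph
\[
I=1-\widetilde h(\varphi,v,p_v),\qquad(\varphi,v,p_v)\in(\R/2\pi\Z)\times Y,
\]
and $\widetilde h$ tends to $h$ in the $C^r$ norm as $\eps\to0$. On this graph $\dot\varphi=\partial\widetilde K/\partial I>0$. Taking $\varphi$ as time, the orbits satisfy
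\begin{equation}\label{reduced}
\frac{dv}{d\varphi}=\frac{\partial\widetilde h}{\partial p_v},\qquad
\frac{dp_v}{d\varphi}=-\frac{\partial\widetilde h}{\partial v}.
\end{equation}

The orbit $\{h=c\}$ of the Hamiltonian $h$ has period
\[
T(c)=4\int_0^{\pi/2}\frac{d\psi}{\sqrt{1+v_c^2(1+\sin^2\psi)}},\qquad G(v_c)=c,\quad v_c>0 .
\]
Therefore $T'(c)<0$. In coordinates $(\vartheta,c)$, where $c=h$ and $\vartheta$ is the normalized time along the orbits, the time $2\pi$ map of $h$ is
\[
\Pi_0(\vartheta,c)=\bigl(\vartheta+4\pi^2/T(c),\,c\bigr).
\]

For small $\eps$, the solutions of (\ref{reduced}) that start at $\varphi=0$ in the smaller annulus $Y'=\{25/32\leq h\leq27/32\}$ remain in $int(Y)$ for $0\leq\varphi\leq2\pi$. They define a map $\Pi$ on $Y'$, which tends to $\Pi_0$ in the $C^{r_0}$ norm. Since (\ref{reduced}) is Hamiltonian, $\Pi$ preserves $\oint p_v\,dv$ on closed curves. So an essential simple closed curve and its image enclose the same area, and they must meet.

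By the twist theorem, $\Pi$ has an essential invariant curve $\Gamma\subset Y'$. Let $\Gamma_\varphi$ be its image at time $\varphi$ under (\ref{reduced}). This is a continuous $2\pi$-periodic family of essential simple closed curves in $int(Y)$. By uniqueness, a solution of (\ref{reduced}) which is off $\Gamma_\varphi$ at some time stays on the same side of $\Gamma_\varphi$ as long as it remains in $Y$. The two boundary circles of $Y$ are on opposite sides, so no solution joins them. $\square$

\medskip

We now place one copy of this obstacle in each negative sector of $P(z)=\re z^k$. Choose $M$ such that $R\subset\{|\zeta|<M\}$, and let
\[
A=\{z:\ \rho/2<|z|^k<M\}=\{\alpha<|z|<\beta\}.
\]
Let $\omega_1,\dots,\omega_k:O\to A$ be the branches of the $k$-th root. They are orientation preserving embeddings with disjoint images.

Let $L$ be a real $2\times2$ matrix with $\det L>0$. Choose $\mu_L>0$ and points $z_{L,1},\dots,z_{L,k}$ so that the affine maps
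\[
\ell_{L,i}(\xi)=z_{L,i}+\mu_LL\xi
\]
send $\sigma(\Delta)$ to $k$ disjoint discs in $A$. By the disc theorem, there is a compactly supported diffeomorphism $\Phi_L$ of $A$ such that
\begin{equation}\label{match}
\Phi_L\circ\ell_{L,i}\circ\sigma=\omega_i\quad\text{on }\Delta,\qquad i=1,\dots,k .
\end{equation}
We extend it by the identity outside $A$.

The function $P\circ\Phi_L$ is our {\em plug}. It has no critical points in $cl(A)$, and it agrees with $P$ near $\partial A$. By (\ref{linear}) and (\ref{match}),
\[
P\circ\Phi_L\circ\ell_{L,i}=B_*\quad\text{on }\sigma(\Delta).
\]
Hence we can fix $\eps_L\in(0,\eps)$ so that $\|U-P\circ\Phi_L\|_{C^r(cl(A))}<\eps_L$ implies $\|U\circ\ell_{L,i}-B_*\|_{C^r(\sigma(\Delta))}<\eps$ for all $i$.

\begin{Lemma}
Let $g$ be a $C^\infty$ metric and $U$ a $C^\infty$ function on $cl(A)$ such that
\[
\|U-P\circ\Phi_L\|_{C^r(cl(A))}<\eps_L,\qquad
\|\mu_L^{-2}\ell_{L,i}^*g-g_0\|_{C^r(\sigma(\Delta))}<\eps\quad(i=1,\dots,k).
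\]
Then no motion of $(g,U)$ with energy $|E|<\eps$ crosses $A$.
\end{Lemma}

\noindent{\bf Proof.} Suppose that $q(t)$ is such a motion. Reversing time if necessary, it has an arc in $cl(A)$ from the inner circle to the outer one. On this arc put $\zeta(t)=\Phi_L(q(t))^k$. Then $|\zeta(t)|$ goes from $\rho/2$ to $M$, and
\[
\re\zeta(t)=P(\Phi_L(q(t)))<U(q(t))+\eps\leq E+\eps<\rho/2 .
\]

Let $t'$ be the last time at which $|\zeta(t)|=\rho$. Then $\zeta(t')\in N^{in}$. Afterwards $\zeta(t)$ leaves $R_1$, and it never touches the right side. So there is a first time $t''>t'$ with $\zeta(t'')\in N^{out}$, and $\zeta([t',t''])\subset N$.

By continuity there is an index $i$ such that $\Phi_L(q(t))=\omega_i(\zeta(t))$ on $[t',t'']$. By (\ref{match}), $q(t)=\ell_{L,i}(\sigma(\zeta(t)))$ on this interval. By Remark 1, after a linear change of time $\sigma(\zeta(t))$ is a motion of $(\mu_L^{-2}\ell_{L,i}^*g,\,U\circ\ell_{L,i})$ with energy $E$. This contradicts Lemma 1. $\square$

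\bigskip

\noindent{\bf Proof of Theorem 1.}

\medskip

Let $t_j=(\alpha/2\beta)^j$ for $j\geq0$, and let $A_j=t_jA$ for $j\geq1$. These annuli have disjoint closures and converge to $0$. Let $\{L_j\}_{j\geq1}$ be a sequence in which every rational $2\times2$ matrix of positive determinant occurs infinitely many times. Define
\[
\Phi(q)=\left\{\begin{array}{ll}
t_j\,\Phi_{L_j}(q/t_j)&\text{ if }q\in A_j,\\
q&\text{ if }q\notin\bigcup_jA_j .
\end{array}\right.
\]
This is a homeomorphism of $\R^2$ and a $C^\infty$ diffeomorphism of $\R^2\setminus\{0\}$.

Next we damp $P\circ\Phi$ to make it smooth at the origin. For $j\geq1$, let $\kappa_j:[0,\infty)\to[0,1]$ be a nondecreasing $C^\infty$ function, equal to $0$ on $[0,t_{j+1}\beta]$ and to $1$ on $[t_j\alpha,\infty)$. The function $\kappa_j(|q|)P(\Phi(q))$ is $C^\infty$ on $\R^2$ and vanishes near $0$. Choose $d_j\in(0,2^{-j})$ so small that $d_j$ times this function has $C^j$ norm at most $2^{-j}$ on $\{|q|\leq\beta\}$. Put
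\[
a(s)=\sum_{j\geq1}d_j\kappa_j(s),\qquad V_0(q)=a(|q|)\,P(\Phi(q)).
\]
Then $V_0$ is $C^\infty$ on $\R^2$, and all its derivatives vanish at $0$.

The function $a$ is smooth, positive and nondecreasing on $(0,\infty)$. On $[t_j\alpha,t_j\beta]$ it has the constant value $a_j=\sum_{i\geq j}d_i$. Writing $\lambda_j=a_jt_j^k$, we get
\begin{equation}\label{scaled}
\lambda_j^{-1}V_0(t_jz)=P(\Phi_{L_j}(z))\qquad\text{for }z\in cl(A).
\end{equation}
Moreover, $V_0=a_1P$ on $\{|q|\geq t_1\beta\}$.

Let $\Theta(z)=a(|z|)^{1/k}z$. The function $s\mapsto s\,a(s)^{1/k}$ maps $(0,\infty)$ onto itself with positive derivative. So $\Theta$ is a homeomorphism of $\R^2$ and a diffeomorphism of $\R^2\setminus\{0\}$. Since $a(|\Phi(q)|)=a(|q|)$, we have
\[
V_0=P\circ\Psi_0,\qquad\text{where }\Psi_0=\Theta\circ\Phi .
\]

Now apply the approximation theorem to $\Psi_0$ on $\Omega=\R^2\setminus\{0\}$, with the compact sets $C_j=\{t_{j+1}\beta\leq|q|\leq t_j\beta\}$, $j\geq0$. Note that $cl(A_j)\subset C_j$. We obtain a real-analytic diffeomorphism $\Psi$ of $\Omega$ such that $V=P\circ\Psi$ satisfies the following conditions.

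\smallskip

i) $|\Psi-\Psi_0|<\frac12|\Psi_0|$ on $\{0<|q|\leq\beta\}$.

ii) $\|V-V_0\|_{C^j(C_j)}<1/j$ for every $j\geq1$.

iii) $|\nabla V-\nabla V_0|<|\nabla V_0|$ on the circle $\{|q|=\beta\}$.

iv) The function $U_j(z)=\lambda_j^{-1}V(t_jz)$ satisfies $\|U_j-P\circ\Phi_{L_j}\|_{C^r(cl(A))}<\eps_{L_j}$ for every $j\geq1$.

\smallskip

\noindent Condition iv) can be met because of (\ref{scaled}).

Set $\Psi(0)=0$ and $V(0)=0$. By i), $\Psi$ is a continuous bijection of $\R^2$, and hence a homeomorphism. By ii), all the derivatives of $V$ tend to $0$ at the origin. So $V$ is $C^\infty$ on $\R^2$ and $0$ is a critical point. There is no other one, because $\Psi$ is a diffeomorphism of $\Omega$ and $P$ has no critical points in $\Omega$. Like $P$, the function $V$ takes negative values in every neighborhood of $0$. By iii) and Example 1, $i(\nabla V,0)=1-k$. This proves a).

\medskip

To prove b), let $g$ be a $C^\infty$ metric near $0$, regarded as a function with values in the positive definite matrices. There is a rational matrix $L$, with $\det L>0$, such that the constant metric $L^Tg(0)L$ is at distance less than $\eps/2$ from $g_0$. Let $J$ be the infinite set of those $j$ with $L_j=L$.

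For large $j\in J$ consider the metric $g_j(z)=g(t_jz)$ on $cl(A)$. We have
\[
(\mu_L^{-2}\ell_{L,i}^*g_j)(\xi)=L^T\,g\bigl(t_j\ell_{L,i}(\xi)\bigr)\,L .
\]
As $j\to\infty$ this converges to $L^Tg(0)L$ in $C^r(\sigma(\Delta))$. By iv), Lemma 2 applies to $(g_j,U_j)$ for all large $j\in J$.

The change of variable $q=t_jz$ transforms $(g,V)$ into $(t_j^2g_j,\lambda_jU_j)$. By Remark 1 we conclude that, for all large $j\in J$, no motion of $(g,V)$ with $|E|<\eps\lambda_j$ crosses $A_j$.

For such a $j$, the conditions $|q(0)|<t_j\alpha$ and $|E|<\eps\lambda_j$ define a neighborhood of $(0,0)$ in phase space. A motion which starts there satisfies, as long as it is defined,
\[
|q(t)|<t_j\beta,\qquad
\tfrac12g(\dot q(t),\dot q(t))\leq\eps\lambda_j+\max_{|q|\leq t_j\beta}|V(q)| .
\]
It stays in a compact set, so it is defined for all $t\in\R$. Both bounds tend to $0$ as $j\to\infty$. Therefore the origin is Lyapunov stable. $\square$

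\begin{Remark}
For the Euclidean metric and the potential $V_0$, the twist theorem is not needed. In that case Lemma 1 is used only for $(g_0,B_*)$, where it follows from the conservation of $h$. So the negative answer to the question of the Introduction is elementary. The twist theorem is what gives all kinetic energies at once, and analyticity away from the origin.
\end{Remark}

\medskip

\noindent{\bf Proof of Theorem 2.}

\medskip

Let $V_k$ denote the potential given by Theorem 1 for the integer $k$. If $d\leq0$, take
\[
V(q)=V_{1-d}(q_1,q_2)+\sum_{i=3}^nq_i^2 .
\]
If $d\geq1$, so that $n\geq4$, take
\[
V(q)=V_2(q_1,q_2)+V_{d+1}(q_3,q_4)+\sum_{i=5}^nq_i^2 .
\]
In both cases $0$ is the only critical point, and it is not a local minimum. The index of a product of vector fields is the product of their indices, which gives $d$ in the first case and $(-1)(-d)=d$ in the second. Newton's equations split into independent systems, and the origin is stable for each of them. $\square$

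\bigskip

\noindent{\bf Proof of Theorem 3.}

\medskip

Take $k=1$, and let $L$ be the identity matrix. This time let $t_j=(2\beta/\alpha)^j$ and $A_j=t_jA$, for $j\geq1$. Define $\Phi(q)=t_j\Phi_L(q/t_j)$ on $A_j$, and $\Phi(q)=q$ elsewhere. The annuli go to infinity, so $\Phi$ is a $C^\infty$ diffeomorphism of $\R^2$. Its differential takes values in a compact set of invertible matrices. Hence $|\nabla\re\Phi|$ lies between two positive constants.

By the approximation theorem there is a real-analytic diffeomorphism $\Psi$ of $\R^2$ such that $V=\re\Psi$ has two properties. First, $|\nabla V|$ also lies between two positive constants. Second, for every $j$ the function $z\mapsto t_j^{-1}V(t_jz)$ is at distance less than $\eps_L$ from $P\circ\Phi_L$ in $C^r(cl(A))$.

We have $\mu_L^{-2}\ell_{L,1}^*g_0=g_0$. So Lemma 2 and Remark 1 show that no solution with $|E|<\eps t_j$ crosses $A_j$. Given any solution, choose $j$ so large that $|E|<\eps t_j$ and $|q(0)|<t_j\alpha$. Then $|q(t)|<t_j\beta$ as long as the solution is defined. By conservation of energy its velocity is also bounded, and it is defined on all of $\R$. $\square$

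\bigskip

\noindent{\bf Final Remarks.}

\medskip

i) A change of coordinates can be transferred from the potential to the metric. So Theorem 1 b) shows that $V\circ f$ is stable for $\ddot q=-\nabla(V\circ f)(q)$, for every germ $f$ of $C^\infty$ diffeomorphism fixing $0$. In particular, even the weaker converse which asks only for instability with {\em some} smooth kinetic energy is false.

\medskip

ii) Any amount of friction destroys the stability in Theorems 1 and 2. Consider $\ddot q=-\nabla V(q)-\gamma\dot q$ with $\gamma>0$, and release the particle at rest from a point near $0$ where $V<0$. If the solution were bounded for $t\geq0$, LaSalle's invariance principle would give an equilibrium of negative energy, and there is none. This classical argument uses only that the critical point is isolated and is not a minimum. Our examples show that it has no conservative counterpart.

\medskip

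iii) The potentials of Theorem 1 are flat at the origin, so they do not conflict with the analytic results of \cite{P1}, \cite{P2} and \cite{T}. With three or more degrees of freedom invariant tori do not separate the energy levels, and we claim Theorem 2 only for the Euclidean kinetic energy. We do not know whether a stable isolated equilibrium with three degrees of freedom can have index greater than $1$.

\end{document}
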